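\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{deff}{Definition}
\newtheorem{theor}{Theorem}
\newtheorem{mytheor}{Theorem}
\renewcommand{\themytheor}{\Alph{mytheor}}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Liouville property of a symmetric random walk is not determined by its Dirichlet form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Recurrence and the decay of return probabilities of a symmetric random walk on a group depend only on its Dirichlet form, up to constants. We show that triviality of the Poisson boundary does not. Every countable amenable group with an ICC quotient carries two symmetric measures of full support whose Dirichlet forms agree up to a factor arbitrarily close to $1$, and exactly one of which is Liouville. No other group does. On a suitable finitely generated group, such a pair exists with both measures of finite entropy. On a finitely generated solvable group, changing the weights of four elements is enough, and the Liouville measures in a segment can form any prescribed $G_\delta$ set.
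\end{abstract}

A probability measure on a countable group is called {\em Liouville} if all its bounded harmonic functions are constant, that is, if its Poisson boundary is trivial. This note is about the stability of this property. For reversible Markov chains, T.~Lyons \cite{Ly87} showed that it can be destroyed by a bounded change of conductances; see also Benjamini \cite{Be91}. The {\em stability problem} asks whether something similar can happen for symmetric random walks on a group. It is usually stated for finitely supported measures, see \cite{Zh22}.

Other properties of random walks are known to be stable, notably recurrence and the decay of return probabilities \cite{PS00}. The proofs compare the Dirichlet forms
\[
\cE_\mu(\varphi)=\frac12\sum_{x,g\in G}\lvert\varphi(x)-\varphi(xg)\rvert^2\mu(g),\qquad \varphi\in\ell^2(G).
\]
Any two non-degenerate symmetric measures of finite support have comparable forms. So the general version of the stability problem is the following: {\em if $\mu$ and $\nu$ are non-degenerate symmetric measures with comparable Dirichlet forms, and $\mu$ is Liouville, must $\nu$ be Liouville?} We answer this question in the negative and find all the groups on which the answer is negative. The finitely supported case is not settled here: all our measures have infinite support.

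\begin{deff}
Two symmetric probability measures $\mu,\nu$ on $G$ are {\em $\eps$-close} if $(1-\eps)\cE_\nu\le\cE_\mu\le(1+\eps)\cE_\nu$.
\end{deff}

There are two classes of groups on which the question is empty. The first part of the next theorem is due to Furstenberg, Kaimanovich and Vershik \cite{KV83} and Rosenblatt \cite{Ro81}. The second is due to Jaworski \cite{Ja04} and Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV19}. A group is {\em ICC} if it is non-trivial and all its non-trivial conjugacy classes are infinite.

\begin{theor}\label{thm: known}
A countable group carries a non-degenerate Liouville measure iff it is amenable. It carries a non-degenerate non-Liouville measure iff it has an ICC quotient.
\end{theor}

Our first result says that stability fails on every remaining group.

\begin{mytheor}\label{thm: all}
Let $G$ be a countable amenable group with an ICC quotient, and let $0<\eps<1$. There are $\eps$-close symmetric measures $\mu,\nu$ of full support on $G$ such that $\mu$ is Liouville and $\nu$ is not.
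\end{mytheor}

\begin{cor}
The Liouville property of non-degenerate symmetric measures on a countable group $G$ is invariant under comparison of Dirichlet forms iff $G$ is non-amenable or has no ICC quotient. For a finitely generated $G$ this means that $G$ is non-amenable or virtually nilpotent.
\end{cor}
\begin{proof}
Combine theorems \ref{thm: known} and \ref{thm: all}. A finitely generated group has no ICC quotient iff it is virtually nilpotent, see \cite{FHTV19}.
\end{proof}

In this generality one cannot ask $\mu$ to have finite entropy, since by Erschler \cite{Er04} no non-degenerate measure of finite entropy on $\Z/2\wr\Z^3$ is Liouville. Several pathologies of Poisson boundaries are specific to infinite entropy \cite{Al24a,Ka24}, so one might hope that finite entropy restores stability. It does not.

\begin{mytheor}\label{thm: entropy}
For every $0<\eps<1$ there are a $3$-generated group and two $\eps$-close non-degenerate symmetric measures $\mu,\nu$ on it, both of finite entropy, such that $\mu$ is Liouville and $\nu$ is not.
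\end{mytheor}

One may also strengthen the notion of closeness, and compare the weights themselves, as Lyons did. Here we impose no condition on the entropy.

\begin{mytheor}\label{thm: four}
Let $G=\Z/2\wr(\Z^2\wr\Z)$ and let $E\subset(0,1)$ be a $G_\delta$ set. There is an affine family $(\mu_t)_{t\in(0,1)}$ of non-degenerate symmetric measures on $G$, which have the same support and differ only in the weights of four elements, such that $\mu_t$ is Liouville iff $t\in E$.
\end{mytheor}

Taking for $E$ a point or its complement, we see that an arbitrarily small change of four weights can destroy or create the Liouville property. No sets other than $G_\delta$ sets can occur:

\begin{cor}
A set $E\subset(0,1)$ is the set of Liouville parameters of an affine family of non-degenerate symmetric measures on some countable group iff it is a $G_\delta$ set.
\end{cor}
\begin{proof}
Put $\bar\mu_t=(\mu_t+\delta_e)/2$. By \cite{KV83}, $\mu_t$ is Liouville iff $\inf_m\lVert g\bar\mu_t^{*m}-\bar\mu_t^{*m}\rVert=0$ for every $g$. Each of these norms is continuous in $t$, so this is a $G_\delta$ condition. The converse is theorem \ref{thm: four}.
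\end{proof}

The closest earlier work is that of Forghani and Frisch \cite{FF26}, who showed that a convex combination of Liouville measures need not be Liouville. All proper convex combinations of two given measures are comparable to one another, and theorem \ref{thm: four} shows that the Liouville property can change among these. I know of no earlier example of two non-degenerate symmetric measures with comparable Dirichlet forms of which exactly one is Liouville.

The starting point of the proofs is Alpeev's version \cite{Al24b} of the Kaimanovich--Vershik--Rosenblatt construction. He mixes uniform measures on F\o lner sets of various amenable subgroups. When such a step follows a prefix $q$, it erases a left multiplication by $g$ as soon as $q^{-1}gq$ lies in the subgroup used. In theorem \ref{thm: all} we hide the F\o lner steps between two switching elements, in the sense of \cite{FHTV19,EK23}. This stops them from erasing, but the Dirichlet form still dominates them. In theorem \ref{thm: entropy} we compare a mixture of uniform measures on finite abelian groups of matrices with the corresponding mixture of matrices of rank one. In theorem \ref{thm: four} the subgroups are chosen so that the conjugate lands in them only for prefixes typical of the prescribed parameters. Detecting weights by a law of large numbers is the idea behind the examples in \cite{Ly87,Be91}.

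\section{Notation}

A measure is {\em non-degenerate} if its support generates the group as a semigroup. We write $\lambda_F$ for the uniform measure on a finite set $F$, and $\lVert\cdot\rVert$ for the $\ell^1$ norm. The random walk is $w_m=X_1\cdots X_m$, where the steps $X_i$ are independent with law $\mu$. A function $h$ is {\em harmonic} if $h(x)=\sum_gh(xg)\mu(g)$ for all $x$.

Our measures are given as mixtures. We sample a step by first choosing a component and then an element, and stopping times may depend on both choices. For a bounded harmonic $h$ and an almost surely finite stopping time $\tau$ we have
\begin{equation}\label{eq: stopping}
h(x)=\Ex\,h(xw_\tau).
\end{equation}
For every $T\subset G$ the function
\begin{equation}\label{eq: trap}
h_T(x)=\Prob(xw_m\in T\text{ for all large }m)
\end{equation}
is bounded and harmonic. We also use the entropy criterion \cite{De80,KV83}: a non-degenerate measure of finite Shannon entropy is Liouville iff $H(w_N)/N\to0$.

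An element of a wreath product is a configuration of lamps together with the position of a walker. Right multiplication by an element of the lamp group changes the lamp at the position of the walker.

\section{Construction}\label{sec: construction}

Let $G$ be as in theorem \ref{thm: all} and let $\pi\colon G\to Q$ be an ICC quotient. We write $x\equiv y$ if $\pi(x)=\pi(y)$, and fix $g_0\not\equiv e$. We need the following result from \cite[Section 2]{FHTV19}.

\begin{theor}\label{thm: switching}
Let $Q$ be a countable amenable ICC group and $X\subset Q$ a finite symmetric set. There are infinitely many $r\in Q$ such that $X\cap r^{i}Xr^{j}\subset\{e\}$ for all $i,j\in\{1,-1\}$.
\end{theor}

Let $Y\subset G$ be a finite symmetric set containing $e$. We say that $r\in G$ {\em separates} $Y$ if for all $x,y,x',y'\in Y$ and $i,j\in\{1,-1\}$:
\begin{enumerate}
\item[(S1)] $xr^iy\not\equiv x'$;
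\item[(S2)] $xr^iy\equiv x'r^jy'$ implies $x\equiv x'$.
\end{enumerate}
Such an $r$ exists. Apply theorem \ref{thm: switching} to $X=\pi(Y)^2$ and take $\pi(r)\notin\pi(Y)^3$. The latter condition gives (S1). The relation in (S2) reads $x'^{-1}x\equiv r^jy'y^{-1}r^{-i}$, so that $x'^{-1}x\equiv e$.

For $n\ge10$ put
\[
p_n=\frac{10}{n(n+1)},\qquad L_n=n(n+1),
\]
so that $\sum_{k\ge n}p_k=10/n$. Let $(c_n)_{n\ge10}$ list the elements of $G$. Start with $A_{10}=\{e,g_0,g_0^{-1}\}$. Given $A_n$, put $W_n=A_n^{L_n}$ and make the following choices:
\begin{enumerate}
\item $F_n$ is a finite symmetric set with $\lVert a\lambda_{F_n}-\lambda_{F_n}\rVert\le1/n$ for all $a\in W_n$;
\item $r_n$ separates $B_n=(W_n\cup F_n)^2$;
\item $s_n$ separates $C_n=(B_n\cup\{r_n,r_n^{-1}\})^3$;
\item $\Sigma_n$ is the support of the symmetric measure
\[
\sigma_n=\tfrac16\big(\delta_{r_n}+\delta_{r_n^{-1}}+\delta_{s_n}+\delta_{s_n^{-1}}+r_n\lambda_{F_n}s_n+s_n^{-1}\lambda_{F_n}r_n^{-1}\big);
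\]
\item $A_{n+1}=A_n\cup F_n\cup\Sigma_n\cup\{c_n,c_n^{-1}\}$.
\end{enumerate}
With $\kappa=\eps/9$ we define
\[
\nu=\sum_{n\ge10}p_n\Big((1-2^{-n})\sigma_n+2^{-n-1}(\delta_{c_n}+\delta_{c_n^{-1}})\Big),\qquad
\mu=(1-\kappa)\nu+\kappa\sum_{n\ge10}p_n\lambda_{F_n}.
\]
Both measures are symmetric and have full support. The index $n$ of the chosen component is the {\em level} of a step. For both walks the levels are independent with law $(p_n)$, and every step of level less than $n$ lies in $A_n$.

\begin{lem}\label{lem: close}
The measures $\mu$ and $\nu$ are $\eps$-close.
\end{lem}
\begin{proof}
Fix $\varphi\in\ell^2(G)$ and put $D(g)=\lVert\varphi-\varphi(\cdot\,g)\rVert_2$. Then $D(g^{-1})=D(g)$ and $D(gg')\le D(g)+D(g')$. Hence for $f\in F_n$,
\[
D(f)^2\le3\big(D(r_n)^2+D(r_nfs_n)^2+D(s_n)^2\big).
\]
Averaging over $f$ gives $\cE_{\lambda_{F_n}}\le9\cE_{\sigma_n}$, and so $\sum_np_n\cE_{\lambda_{F_n}}\le10\cE_\nu$. Therefore $(1-\kappa)\cE_\nu\le\cE_\mu\le(1+9\kappa)\cE_\nu$.
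\end{proof}

\begin{lem}\label{lem: decoding}
Let $a,b,a',b'\in W_n$ and $x,x'\in\Sigma_n$. Then $axb\not\equiv a'$, and $axb\equiv a'x'b'$ implies $a\equiv a'$.
\end{lem}
\begin{proof}
We drop the index $n$. The product $axb$ has one of three forms:
\begin{enumerate}
\item[(I)] $ar^{\pm1}b$, which belongs to $C$;
\item[(II)] $as^{\pm1}y$ with $y\in C$, when $x=s^{\pm1}$ or $x\in s^{-1}Fr^{-1}$;
\item[(III)] $(arf)sb$ with $f\in F$, where $arf\in C$.
\end{enumerate}
By (S1) for $s$, a product of form (II) or (III) is not congruent to any element of $C$. By (S1) for $r$, a product of form (I) is not congruent to any element of $W$. This proves the first claim, and shows that (I) is never congruent to (II) or (III).

If two products of form (I) are congruent, then $a\equiv a'$ by (S2) for $r$. In the remaining cases (S2) for $s$ shows that the factors to the left of $s^{\pm1}$ are congruent. For two products of form (II) this says $a\equiv a'$. For two of form (III) it says $arf\equiv a'rf'$, and $a\equiv a'$ by (S2) for $r$. For one of each form it contradicts (S1) for $r$.
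\end{proof}

\section{Exactly one of the two boundaries is trivial}

We will twice use the estimate
\begin{equation}\label{eq: waiting}
\Prob(\text{the first $L_n$ steps all have level at most $n$})=\Big(1-\frac{10}{n+1}\Big)^{L_n}\le e^{-n}.
\end{equation}

\begin{lem}\label{lem: trivial}
The measure $\mu$ is Liouville.
\end{lem}
\begin{proof}
Call a step a {\em record} if its level exceeds all previous levels, and an {\em eraser} if it is taken from one of the components $\lambda_{F_n}$. Each step is an eraser with probability $\kappa$, independently of the levels. There are infinitely many records, so almost surely infinitely many of them are erasers. By \eqref{eq: waiting} and the Borel--Cantelli lemma, for all large $n$ a record of level $n$ can only occur before time $L_n$.

Fix $g\in G$ and take $N$ with $g\in A_N$. Let $\tau$ be the first time at which the step is an eraser and a record, its level $n$ is at least $N$, and $\tau<L_n$. This stopping time is almost surely finite. Conditionally on $\tau$, $n$ and $q=w_{\tau-1}$, the position $w_\tau$ has law $q\lambda_{F_n}$. Both $q$ and $gq$ belong to $W_n$, so $\lVert gq\lambda_{F_n}-q\lambda_{F_n}\rVert\le2/N$. By \eqref{eq: stopping}, every bounded harmonic $h$ satisfies $\lvert h(g)-h(e)\rvert\le2\lVert h\rVert_\infty/N$. It remains to let $N\to\infty$.
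\end{proof}

\begin{lem}\label{lem: nontrivial}
The measure $\nu$ is not Liouville.
\end{lem}
\begin{proof}
Consider finite sequences of possible $\nu$-steps, together with their levels. Call such a sequence {\em good} if each of its non-empty initial segments has the following property, where $n$ is the highest level in the segment: the segment has fewer than $L_n$ terms, exactly one of them has level $n$, and this term lies in $\Sigma_n$. The empty sequence is good.

All initial segments of the walk are good, unless for some $n$ one of the following happens:
\begin{itemize}
\item the first two steps of level at least $n$ both have level $n$;
\item the first step of level at least $n$ has level $n$ and is not taken from $\sigma_n$;
\item the first $L_n$ steps all have level at most $n$.
\end{itemize}
The total probability of these events is at most $\sum_{n\ge10}\big((n+1)^{-2}+2^{-n}+e^{-n}\big)<1/4$.

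We claim that $g_0w\not\equiv w'$ whenever $w$ and $w'$ are products of good sequences. This is clear if both sequences are empty. Otherwise we use induction on the highest level $n$ present in either of them. If $n$ occurs in the first sequence, then $g_0w=(g_0v)xb$ with $x\in\Sigma_n$ and $g_0v,b\in W_n$, where $v$ is the product of a good sequence with levels less than $n$. If it does not, then $g_0w\in W_n$. The same description applies to $w'$, with $e$ in place of $g_0$. By lemma \ref{lem: decoding}, $g_0w\equiv w'$ would force $n$ to occur in both sequences and would give $g_0v\equiv v'$. This contradicts the induction hypothesis.

Let $T$ be the set of products of good sequences. We have shown that $g_0T\cap T=\varnothing$, and that the walk stays in $T$ forever with probability at least $3/4$. So the function \eqref{eq: trap} satisfies $h_T(e)\ge3/4$ and $h_T(g_0)\le1/4$.
\end{proof}

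\begin{proof}[Proof of theorem \ref{thm: all}]
Combine lemmata \ref{lem: close}, \ref{lem: trivial} and \ref{lem: nontrivial}.
\end{proof}

\section{Finite entropy does not restore stability}

The lamps in this section are unitriangular matrices. A step of level $n$ copies information from one coordinate block to the next. A uniformly random matrix copies the whole block, while a matrix of rank one copies a small part of it, and yet the two have almost the same Dirichlet form.

\paragraph{The lamp group.}
Fix an odd prime $q\ge1/\eps$. For $n\ge9$ let $V_n$ be a vector space over $\F_q$ of dimension $d_n=2^{10n^2}$. Put $V=\bigoplus_{n\ge9}V_n$, and write $v^{(n)}$ for the components of $v\in V$. For $n\ge10$ put
\[
k_n=2^{7n^2},\qquad a_n=\frac{d_{n-1}}{k_n},\qquad b_n=\frac{d_n}{k_n}=2^{3n^2},\qquad p_n=c\,2^{-8n^2},
\]
where $c$ is such that $\sum_{n\ge10}p_n=1$. The numbers $a_n\le b_n$ are positive integers, and
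\begin{equation}\label{eq: parameters}
\sum_np_nb_n^2<\infty,\qquad p_nk_n\to0,\qquad \frac{p_n}{p_{n+1}}=2^{16n+8},\qquad\frac{b_n}{a_n}=2^{20n-10}.
\end{equation}

When dealing with level $n$, we identify $V_{n-1}$ with the space of $k_n\times a_n$ matrices and $V_n$ with the space of $k_n\times b_n$ matrices. For an $a_n\times b_n$ matrix $A$, let $u_n(A)$ be the linear map of $V$ that adds $v^{(n-1)}A$ to $v^{(n)}$ and keeps the other components. Linear maps act on the right. The maps $u_n(A)$ form a finite abelian group $K_n$.

Let $\rho_n$ be the law of $u_n(\alpha\beta)$, where the column $\alpha\in\F_q^{a_n}$ and the row $\beta\in\F_q^{b_n}$ are uniform and independent. Put
\[
\mu_0=\sum_{n\ge10}p_n\rho_n,\qquad\nu_0=\sum_{n\ge10}p_n\lambda_{K_n}.
\]
Let $\iota$ act on $V_n$ as multiplication by $(-1)^n$, so that $\iota u_n(A)\iota=u_n(-A)$. The lamp group $L$ is generated by $\iota$ and all the $K_n$.

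\paragraph{The group and the measures.}
We pass to a finitely generated group by the embedding of B.~H.~Neumann and H.~Neumann \cite{NN59}. Let $g_1,g_2,\ldots$ list all elements $u_n(A)$ with $A$ of rank one, and let $n(j)$ be the level of $g_j$. Choose integers $0=x_0<x_1<x_2<\cdots$ with $x_j\ge2x_{j-1}$ and
\begin{equation}\label{eq: sparse}
\sum_{j:\,n(j)=n}\frac1{x_j}\le p_n\qquad\text{for all }n.
\end{equation}
One more lower bound on the $x_j$ will be imposed in the proof of lemma \ref{lem: positive}.

Let $f\in L^\Z$ take the value $g_j$ at $x_j$ for $j\ge1$, and be trivial elsewhere. We regard $L$ as the lamp group at $0$. Let $G\le L^\Z\rtimes\Z$ be generated by $f$, $\iota$ and the shift $s$. The commutator of $\iota$ with a suitable shift of $f$ is $g_j^{\pm2}$, and $g_j$ has odd order. Hence $L\le G$.

Let $\theta$ be uniform on $\{s,s^{-1},f,f^{-1},\iota\}$ and put
\[
\mu=\tfrac12(\theta+\mu_0),\qquad\nu=\tfrac12(\theta+\nu_0).
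\]
These measures are symmetric and non-degenerate, and have finite entropy by \eqref{eq: parameters}. The position $Z_i$ of the walker is a lazy simple random walk on $\Z$. A step from $L$ multiplies the lamp at $Z_i$. A step $f^{\pm1}$ multiplies the lamp at $Z_i+x_j$ by $g_j^{\pm1}$, for every $j\ge1$.

\begin{lem}\label{lem: rank one}
We have $(1-1/q)\cE_\nu\le\cE_\mu\le\cE_\nu$.
\end{lem}
\begin{proof}
It is enough to compare $\rho_n$ with $\lambda_{K_n}$. Decompose the right regular representation of $G$ according to the characters of $K_n$. They have the form $u_n(A)\mapsto\exp(2\pi i\operatorname{tr}(AB)/q)$. On the component of the trivial character both forms vanish. For $B\ne0$, the character has mean $0$ with respect to $\lambda_{K_n}$. Its mean with respect to $\rho_n$ is $\Prob(\beta B=0)=q^{-\operatorname{rank}B}$, which lies in $(0,1/q]$.
\end{proof}

\begin{lem}\label{lem: zero}
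For the $\mu$-walk, $H(w_N)/N\to0$.
\end{lem}
\begin{proof}
We describe $w_N$ by a uniquely decodable code of small expected length. Below, $C$ denotes constants depending only on $q$. Let $R=\max_{i\le N}\lvert Z_i\rvert$, so that $\Ex R^2\le CN$.

{\em Far lamps.} Record $R$, $Z_N$, and, for each site in $[-R,R]$, the sum modulo $q$ of the exponents of the $f$-steps made there. The expected cost is $O(\sqrt N)$. If $\lvert z\rvert>5R$, then $[z-R,z+R]$ does not contain $0$ and contains at most one $x_j$, since two such points would both be at most $4R$. So the lamp at $z$ is determined by the recorded data. We call the other lamps {\em near}.

{\em Counting letters.} Write each near lamp as the word formed by the factors it has received. Merge every maximal block of consecutive factors that come from $f$-steps with the same index $j$ into a single power of $g_j$. The word now consists of copies of $\iota$ and of {\em letters} $u_n(\alpha\beta)$. We claim that the expected total number of letters of level $n$ in the near lamps is at most $CNp_n$.

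The steps from $\mu_0$ contribute at most $Np_n$. Now fix $j$. A letter of index $j$ can occur in a near lamp only if $x_j\le6R$, and it can occur in at most $2R+1$ lamps. So the letters that are the first of index $j$ in their lamps number at most $18R^2/x_j$.

Between two successive letters of index $j$ in the lamp at $z$, the walker visits $z-x_{j'}$ for some $j'\ne j$, $j'\ge0$. Thus it makes an excursion from $z-x_j$ to distance at least $x_j/2$. A given time starts such an excursion from the current position with probability at most $2/x_j$, and the starting time determines $z$. Hence the expected number of letters of index $j$ is at most $CN/x_j$. The claim follows from \eqref{eq: sparse}.

{\em Near lamps.} Move all copies of $\iota$ to the end of each word, and record the parity of their number. This only changes the signs of some rows $\beta$. It remains to describe the product of the letters in each near lamp. Fix $10\le l<n$.

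First record, for each near lamp, the subword of letters of level greater than $l$. A letter of level $r$ takes at most $Cb_r$ bits, so the expected cost is at most $O(\sqrt N)+CN\sum_{r>l}p_rb_r$. This subword determines the action of the product on $V_r$ for all $r\ge l$.

Next fix a basis of $V_9\oplus\dots\oplus V_{l-1}$, and let $D$ be its size. For each near lamp and each basis vector, apply the letters one at a time, and denote the current vector by $v$. At every letter $u_n(\alpha\beta)$ of level $n$, record the column $v^{(n-1)}\alpha\in\F_q^{k_n}$. These columns and the recorded subword determine the final components of $v$ in all $V_r$ with $r\ge n$. Record the final components in $V_9,\ldots,V_{n-1}$ directly; this takes a number of bits per lamp that does not depend on $N$.

We have described $w_N$ completely, and so
\[
\limsup_{N\to\infty}\frac{H(w_N)}N\le C\sum_{r>l}p_rb_r+CDp_nk_n.
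\]
Here $D$ depends only on $l$. Let $n\to\infty$ and then $l\to\infty$, and use \eqref{eq: parameters}.
\end{proof}

\begin{lem}\label{lem: positive}
If the $x_j$ grow fast enough, then $\liminf H(w_N)/N>0$ for the $\nu$-walk.
\end{lem}
\begin{proof}
By an {\em $n$-step} we mean a step taken from the component $\lambda_{K_n}$ of $\nu_0$. Suppose that a $10$-step is made at time $i$ at the site $z$. Put $\tau_{10}=i$. For $n\ge11$ let $\tau_n$ be the time of the first $n$-step at $z$ after time $i$; it is finite by recurrence. Call $i$ {\em good} if:
\begin{enumerate}
\item[(a)] the next $\nu_0$-step at $z$ is an $11$-step, and $\tau_{11}<\tau_{12}<\cdots$;
\item[(b)] for each $n\ge11$, the rows of the matrices of all $n$-steps made at $z$ during $[\tau_n,\tau_{n+1})$ are jointly linearly independent;
\item[(c)] for each $j$ with $n(j)\ge11$, the walker does not visit $z-x_j$ during $[i,\tau_{n(j)+1}]$.
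\end{enumerate}

The $\nu_0$-steps made at $z$ after time $i$ are independent with law $\nu_0$. Condition on the first of them being an $11$-step. Then (a) fails with probability at most $\sum_{n\ge12}2^{-16n-8}$. The number of $n$-steps at $z$ between $i$ and $\tau_{n+1}$ has mean at most $1+p_n/p_{n+1}\le2^{16n+9}$. So it exceeds $b_n/(2a_n)=2^{20n-11}$ with probability at most $2^{20-4n}$. If it does not, then (b) concerns at most $b_n/2$ independent uniform rows of length $b_n$, and fails with probability at most $q^{-b_n/2}$. Summing over $n\ge11$, we see that (a) and (b) hold with unconditional probability at least $p_{11}/2$.

The joint law of the times $\tau_n-i$ and the displacements of the walker does not depend on the $x_j$. We therefore choose the $x_j$ so large that (c) fails with probability at most $p_{11}/4$. Then the expected number of good times $i\le N$ is at least $Np_{10}p_{11}/8$.

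Let $\mathcal S$ consist of all the data of all the steps, except for the matrices $A_i$ of the $10$-steps. The set of good times is determined by $\mathcal S$. Fix a non-zero $v\in V_9$, and apply to it each lamp of $w_N$. The resulting family of vectors is a function of $w_N$. Conditionally on $\mathcal S$, it is an affine function of the independent uniform matrices $A_i$. Indeed, the component in $V_9$ always equals $\pm v$, a $10$-step adds $\pm vA_i$ to the component in $V_{10}$, and $K_{10}$ acts trivially on $\bigoplus_{n\ge10}V_n$. So $H(w_N\mid\mathcal S)$ is at least $\log q$ times the expected rank of the linear part of this function. It remains to show that this rank is at least the number of good times $i\le N$.

Fix a matrix $A$ with $vA\ne0$. Substitute $A_i=\gamma_iA$ at the good times, where the scalars $\gamma_i$ are not all zero, and $A_i=0$ at the other times. We must show that the linear part does not vanish. Let $i$ be the first time with $\gamma_i\ne0$ and let $z$ be its site. The coordinate of the linear part at $z$ is the value at time $N$ of a vector $y$ that evolves as follows. At time $i$ it is a non-zero element of $V_{10}$. Afterwards it is multiplied by the factors received by the lamp at $z$, and elements of $V_{10}$ are added to it at the $10$-steps made at $z$.

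We show by induction that $y^{(n)}\ne0$ throughout $[\tau_n,\tau_{n+1})$. For $n=10$ this follows from (a). Let $n\ge11$. By (c), at any time in this interval
\[
y^{(n)}=\pm y_1M_1\pm\dots\pm y_rM_r,
\]
where $M_1,\ldots,M_r$ are the matrices of the $n$-steps made at $z$ since time $i$, and $y_1,\ldots,y_r$ are the values of $y^{(n-1)}$ just before these steps. We have $y_1\ne0$ by the induction hypothesis, so $y^{(n)}\ne0$ by (b). The intervals $[\tau_n,\tau_{n+1})$ cover $[i,\infty)$. Hence $y\ne0$ at time $N$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm: entropy}]
The measures are $\eps$-close by lemma \ref{lem: rank one}. By the entropy criterion and lemmata \ref{lem: zero} and \ref{lem: positive}, $\mu$ is Liouville and $\nu$ is not.
\end{proof}

\section{Four weights suffice}

Let $\Gamma=\Z^2\wr\Z$. Denote by $s$ the shift and by $u,v$ the standard generators of the lamp group $\Z^2$. Put
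\[
\theta_t=\frac14(\delta_s+\delta_{s^{-1}})+\frac t4(\delta_u+\delta_{u^{-1}})+\frac{1-t}4(\delta_v+\delta_{v^{-1}}).
\]
We will choose finite sets $T_n\subset\Gamma$, with $T_0=\{e\}$. Let $\Lambda_n$ be the finite subgroup of $G=\Z/2\wr\Gamma$ formed by the configurations supported in $T_n^{-1}$, and define
\[
\mu_t=\frac12\theta_t+\frac12\sum_{n\ge0}2^{-n-1}\lambda_{\Lambda_n}.
\]
These measures are symmetric and non-degenerate, and only the weights of $u^{\pm1},v^{\pm1}$ depend on $t$.

Let $(y_m)$ be the projection of the walk to $\Gamma$. Its step distribution is $(\theta_t+\delta_e)/2$, whatever the sets $T_n$ are. For $y\in\Gamma$, let $U(y)$ and $V(y)$ be the sums of the squares of the first and of the second coordinates of the lamps of $y$. The next lemma shows that the parameter $t$ can be read off from the position of the walk.

\begin{lem}\label{lem: lln}
For every $\eta>0$, the probability that
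\[
\Big\lvert\frac{U(y_m)}m-\frac t4\Big\rvert\le\eta\quad\text{and}\quad\Big\lvert\frac{V(y_m)}m-\frac{1-t}4\Big\rvert\le\eta\qquad\text{for all }m\ge M
\]
tends to $1$ as $M\to\infty$, uniformly in $t$.
\end{lem}
\begin{proof}
Let $\ell_m$ be the first coordinate of the lamp of $y_m$ at the current site in $\Z$. A step $u^{\pm1}$ changes $U$ by $1\pm2\ell_m$, so $U(y_m)-tm/4$ is a martingale. The moment $\Ex\ell_m^2$ is at most the expected number of earlier visits to the current site, which is $O(\sqrt m)$. So the $m$-th increment of the martingale has variance $O(\sqrt m)$, uniformly in $t$. By the H\'ajek--R\'enyi inequality for martingales, the first bound fails for some $m\ge M$ with probability $O(\eta^{-2}M^{-1/2})$. The same argument applies to $V$.
\end{proof}

Write $E$ as a decreasing intersection of open subsets of $(0,1)$. Cover each of these open sets by countably many compact intervals $C$, and enlarge every $C$ to an open interval $J$ inside the same open set, in such a way that each point lies in finitely many of these $J$. List all the resulting pairs as $(C_n,J_n)_{n\ge1}$, adding empty pairs if necessary. Then every $t\in E$ lies in infinitely many $C_n$, and every $t\notin E$ lies in only finitely many $J_n$. Take open intervals $I_n$ with $C_n\subset I_n$ and $\overline{I_n}\subset J_n$, and put
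\[
S_n=\Big\{y\in\Gamma:\ U(y)+V(y)\ge M_n,\ \ \frac{U(y)}{U(y)+V(y)}\in I_n\Big\}.
\]

Since $U(y_m)+V(y_m)\le m^2$, the walk cannot visit $S_n$ before time $\sqrt{M_n}$. So by lemma \ref{lem: lln} we can choose $M_n$ such that
\begin{enumerate}
\item[(i)] for $t\notin J_n$, the walk ever visits $S_n$ with probability at most $2^{-n}$.
\end{enumerate}
By the same lemma we can then choose $m_n'>m_n\ge n$ such that
\begin{enumerate}
\item[(ii)] for $t\in C_n$, with probability at least $1-2^{-n}$ we have $y_m\in S_n$ for all $m\ge m_n$, and some step during $(m_n,m_n']$ is taken from the $n$-th component $\lambda_{\Lambda_n}$.
\end{enumerate}
These choices do not depend on the sets $T_n$. For $n\ge1$ we define $T_n$ as the intersection of $S_n$ with the ball of radius $m_n'$ for the generators $s,u,v$.

\begin{proof}[Proof of theorem \ref{thm: four}]
Let $\zeta\in G$ be the configuration in which only the lamp at $e\in\Gamma$ is lit. A step from $\lambda_{\Lambda_n}$ made at the position $y$ randomizes the lamps in $yT_n^{-1}$. This set contains $e$ iff $y\in T_n$; equivalently, iff $y^{-1}\zeta y\in\Lambda_n$. We call such a step an {\em erasure}. No other step changes the lamp at $e$.

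Let $t\notin E$. By (i) and the Borel--Cantelli lemma, almost surely the walk visits only finitely many of the sets $T_n$. It visits each of them finitely often, since $U(y_m)+V(y_m)\to\infty$. So there are only finitely many erasures. By the Markov property there is $y\in\Gamma$ such that the walk started at $y$ has no erasures at all with probability greater than $1/2$. Let $T\subset G$ be the set of elements whose lamp at $e$ is off. The function \eqref{eq: trap} satisfies $h_T(y)>1/2>h_T(\zeta y)$, so $\mu_t$ is not Liouville.

Let $t\in E$. By (ii) and the Borel--Cantelli lemma, almost surely there are infinitely many erasures. Every point of $\Gamma$ is reached with positive probability, so the same holds for the walk started at any $g\in G$. Let $\tau$ be the time of its first erasure. The law of $gw_\tau$ is invariant under left multiplication by $\zeta$. By \eqref{eq: stopping}, $h(\zeta g)=h(g)$ for every bounded harmonic $h$ and every $g$. Left translates of $h$ are harmonic too, so $h$ is invariant under all conjugates of $\zeta$. Therefore it descends to a harmonic function on $\Gamma$.

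The walk on $\Gamma$ projects to a recurrent walk on $\Z$. By \eqref{eq: stopping}, $h$ is determined by its restriction to the abelian group $\bigoplus_\Z\Z^2$, and this restriction is harmonic for the first return measure, which is non-degenerate. By the Choquet--Deny theorem for abelian groups, $h$ is constant. So $\mu_t$ is Liouville.
\end{proof}

\end{document}
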